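\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\sG}{\mathscr{G}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{say}[thm]{\!\!}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Regular foliations on compact quotients of products of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
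\maketitle

\begin{abstract}
We classify the regular holomorphic foliations, of any rank, on compact complex manifolds uniformized by a product of balls: each of them is induced by the projection onto some of the factors. No assumption is made on the lattice. We then determine the equivariant holomorphic maps of constant rank on a product of balls, and the holomorphic submersions from its compact quotients, with no restriction on the target.
\end{abstract}

\tableofcontents

\section{Introduction}

A classical theorem of Bott implies that a complex projective space has no regular foliation of positive rank and codimension (see \cite{bott}). More generally, regular foliations on rational homogeneous manifolds come from fibrations (see \cite{lobianco_pereira}). It is natural to ask for the corresponding classification on compact quotients of bounded symmetric domains. These manifolds contain no rational curves and have no vector fields, and their Picard number can be large.

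If the foliation has a holomorphic complement in the tangent bundle, the K\"ahler--Einstein metric shows that it comes from a product decomposition of the universal cover (see \cite{beauville}). Regular foliations on surfaces were classified by Brunella in \cite{brunella}. The fact that a compact quotient of the two-dimensional ball has no submersion onto a curve is due to Liu \cite{liu} and Kapovich \cite{kapovich}. In higher dimension, the closest result known to us concerns foliations whose space of leaves is modelled on a ball (see \cite{koziarz_mok}).

\begin{thm*}[Koziarz--Mok]
Let $\Gamma$ be a torsion-free cocompact lattice acting on a bounded symmetric domain $\bD$, and let $\varphi\colon \bD\to\bB^k$ be a holomorphic submersion into the unit ball. Suppose that $\varphi$ is equivariant under a homomorphism $\Gamma\to\Aut(\bB^k)$. Then $\varphi$ is the projection onto a factor of $\bD$, followed by an isomorphism.
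\end{thm*}

\noindent Their method compares an identity between Chern classes with the Schwarz lemma. Both ingredients use the complex hyperbolic metric of the target, and a foliation carries no transverse metric in general.

\medskip

We solve the classification problem for all products of balls. Let $\bD=\bB^{n_1}\times\cdots\times\bB^{n_m}$. For $J\subset\{1,\ldots,m\}$, write $\bD_J:=\prod_{j\in J}\bB^{n_j}$, and let $\pi_J\colon\bD\to\bD_J$ be the projection.

\begin{thm}\label{thmintro:foliations}
Let $X$ be a compact complex manifold whose universal cover is $\bD=\bB^{n_1}\times\cdots\times\bB^{n_m}$, and let $\sG\subset T_X$ be a regular foliation. Then there is a subset $J\subset\{1,\ldots,m\}$ such that the pull-back of $\sG$ to $\bD$ is the foliation by the fibers of $\pi_J$.
\end{thm}

The lattice may be reducible or irreducible, arithmetic or not. The theorem applies for instance to products of curves of genus at least $2$, to products of ball quotients, and to compact quaternionic Shimura varieties. Once the factors of $\bD$ are not permuted by the fundamental group, $X$ has exactly $2^m$ regular foliations, counting $0$ and $T_X$.

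As a consequence, for products of balls, the target in the theorem of Koziarz and Mok can be any complex manifold.

\begin{thm}\label{thmintro:submersions}
Let $X=\Gamma\backslash\bD$ be as in Theorem \ref{thmintro:foliations}, and let $Y$ be a complex manifold.
\begin{enumerate}
\item[\rm (1)] Let $\varphi\colon\bD\to Y$ be a holomorphic map of constant rank, equivariant under a homomorphism $\Gamma\to\Aut(Y)$. Then $\varphi=\psi\circ\pi_J$ for some $J$ and some immersion $\psi\colon\bD_J\to Y$.
\item[\rm (2)] Let $f\colon X\to Y$ be a surjective holomorphic submersion. Then there is a finite \'etale cover $X_1\times X_2\to X$ whose composition with $f$ is the projection onto $X_2$, followed by a finite \'etale cover $X_2\to Y$.
\end{enumerate}
\end{thm}

\medskip

\noindent{\bf Outline of the paper.}
Section 2 fixes notation and contains two lemmas on the geometry of balls. The proof of Theorem \ref{thmintro:foliations} compares two statements on the degree of the normal bundle along each factor of $\bD$. In Section 3, Bott's vanishing theorem expresses this degree as an average of explicit integers, and the nefness of $\sG^*$ shows that the weights are non-negative. Section 4 gives a lower bound for the same degree, which takes the place of the Schwarz lemma. In Section 5, a convexity argument forces equality. This splits the foliation along the factors, and a local argument then shows that each piece is trivial. Theorem \ref{thmintro:submersions} is proved in Section 6.

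\medskip

\noindent{\bf Notation and global conventions.}
Manifolds are connected and complex, and subbundles are holomorphic unless stated otherwise. Chern classes are taken in real cohomology. The symbols $\nabla$ and $\Theta$ stand for the Chern connection of a Hermitian bundle and its curvature. For a multi-index $\ba=(a_1,\ldots,a_m)$, we write $|\ba|=\sum_j a_j$.

\section{Foliations and products of balls}

This section collects the definitions and the metric facts used later.

\begin{say}[Regular foliations]
A \emph{regular foliation} on a manifold $X$ is a subbundle $\sG\subset T_X$ stable under the Lie bracket. Its \emph{normal bundle} is $\sN:=T_X/\sG$. We denote by $r$ the rank of $\sG$ and by $q$ the rank of $\sN$. By the Frobenius theorem, $\sN^*\subset\Omega^1_X$ is locally generated by the differentials of $q$ holomorphic functions.
\end{say}

\begin{say}[The ball]\label{say:ball}
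We give $\bB^k=\{z\in\mathbb{C}^k \mid |z|<1\}$ the invariant K\"ahler metric with potential $-\log(1-|z|^2)$, and we set $\omega:=-\frac{i}{2\pi}\partial\bar\partial\log(1-|z|^2)$. For tangent vectors $v,w$ of type $(1,0)$, we have
\begin{equation}\label{eq:curvature}
\langle\Theta(v,\bar v)w,w\rangle=-|v|^2|w|^2-|\langle v,w\rangle|^2.
\end{equation}
The total Chern form of the tangent bundle is $(1-\omega)^{k+1}$. The norm of a covector $\xi=\sum_l\xi_l\,dz_l$ at the point $z$ is given by
\begin{equation}\label{eq:dual_metric}
|\xi|^2=(1-|z|^2)\Big(\sum_l|\xi_l|^2-\Big|\sum_l\xi_lz_l\Big|^2\Big).
\end{equation}
\end{say}

\begin{say}[Compact quotients]\label{say:setup}
Let $\bD=\bB^{n_1}\times\cdots\times\bB^{n_m}$, and set $\bn:=(n_1,\ldots,n_m)$ and $n:=|\bn|$. The group $G:=\prod_j\mathrm{PU}(n_j,1)$ has finite index in $\Aut(\bD)$. Let $\Gamma\subset G$ be a cocompact lattice acting freely on $\bD$, and set $X:=\Gamma\backslash\bD$. Any manifold as in Theorem \ref{thmintro:foliations} has a finite \'etale cover of this form.

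The product metric descends to $X$, and so does the decomposition
$$T_X=T_1\oplus\cdots\oplus T_m,$$
which is holomorphic, orthogonal and parallel. The form $\omega$ of the $j$-th factor gives a closed semipositive form $\omega_j$ on $X$. Write $\omega^{\ba}:=\prod_j\omega_j^{a_j}$. Then $\omega_j^{n_j+1}=0$, the form $\omega^{\bn}$ is a volume form, and
\begin{equation}\label{eq:chern}
c(T_X)=\prod_{j}(1-\omega_j)^{n_j+1}.
\end{equation}
Since $c_1(T_j^*)=(n_j+1)\omega_j$, the manifold $X$ is projective, and the class of $\omega_j$ is rational and nef.
\end{say}

\begin{notation}\label{notation:degree}
For a real $(1,1)$-form $\gamma$ and $v\in T_X$, set $\gamma[v]:=-2\pi i\,\gamma(v,\bar v)$. Thus $\omega_j[v]=|v|^2$ for $v\in T_j$. If $D$ is a subspace of a fiber of $T_X$, then $\tr_D\gamma$ is the sum of the numbers $\gamma[e]$ over an orthonormal basis of $D$. We use the same notation for the trace of a Hermitian form.

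Let $\mu$ be the probability measure on $X$ proportional to $\omega^{\bn}$. The \emph{$j$-th degree} of a line bundle $\sL$ is
$$\deg_j\sL:=\int_X\tr_{T_j}c_1(\sL,h)\,d\mu
=n_j\,\frac{\int_Xc_1(\sL)\,\omega_j^{n_j-1}\prod_{k\neq j}\omega_k^{n_k}}{\int_X\omega^{\bn}},$$
where $h$ is any smooth Hermitian metric on $\sL$.
\end{notation}

\begin{lemma}\label{lemma:positivity}
Let $X$ be as in \ref{say:setup}, and let $\sG\subset T_X$ be a subbundle of rank $r\ge 1$. Then $\int_Xc_r(\sG^*)\,\omega^{\ba}\ge0$ whenever $|\ba|=n-r$.
\end{lemma}

\begin{proof}
By \eqref{eq:curvature}, $\Omega^1_X$ is Griffiths semipositive, and hence nef. So is its quotient $\sG^*$. By \cite[Theorem 8.2.1]{lazarsfeld}, the class $c_r(\sG^*)$ has non-negative degree on every subvariety of dimension $r$. Its product with $n-r$ rational ample classes is therefore non-negative. Each $\omega_j$ is a limit of such classes.
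\end{proof}

The next lemma is an instance of the rank argument of Calabi \cite{calabi} and Umehara \cite{umehara}.

\begin{lemma}\label{lemma:constant_norm}
Let $z\colon\Delta\to\bB^k$ be a non-constant holomorphic map from a disc, and let $\xi$ be a holomorphic section of $z^*\Omega^1_{\bB^k}$. If $|\xi|$ is constant, then $\xi=0$.
\end{lemma}

\begin{proof}
Suppose that $|\xi|=1$, and set $\eta:=\sum_l\xi_lz_l$. By \eqref{eq:dual_metric},
$$\sum_{l=1}^k|\xi_l|^2=|\eta|^2+\frac{1}{1-|z|^2}=|\eta|^2+\sum_{\alpha\in\mathbb{N}^k}c_\alpha|z^\alpha|^2,$$
where all $c_\alpha$ are positive. A holomorphic function of $(s,\bar t\,)$ is determined by its values on the diagonal. Hence, for $s,t\in\Delta$,
$$\sum_{l=1}^k\xi_l(s)\overline{\xi_l(t)}=\eta(s)\overline{\eta(t)}+\sum_\alpha c_\alpha\, z(s)^\alpha\overline{z(t)^\alpha}.$$
Pick $s_0,\ldots,s_k\in\Delta$ with pairwise distinct images under $z$. There is a non-zero vector $(\lambda_0,\ldots,\lambda_k)$ such that $\sum_e\lambda_e\xi_l(s_e)=0$ for $1\le l\le k$. Evaluate the last identity at $(s_e,s_{e'})$, multiply by $\lambda_e\overline{\lambda_{e'}}$, and sum over $e$ and $e'$. The left-hand side gives zero, and the right-hand side gives a sum of non-negative terms. It follows that $\sum_e\lambda_ez(s_e)^\alpha=0$ for all $\alpha$. This is impossible, since a polynomial can take arbitrary values at the points $z(s_e)$.
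\end{proof}

\section{Bott's vanishing theorem and the degrees of the normal bundle}

In this section we compute the degrees of $\det\sN$ up to the choice of a probability vector. The starting point is the following result (see \cite{bott} and \cite{baum_bott}).

\begin{thm}[Bott]\label{thm:bott}
Let $\sG$ be a regular foliation of codimension $q$ on a complex manifold, with normal bundle $\sN$. Then $c_{k_1}(\sN)\cdots c_{k_s}(\sN)=0$ whenever $k_1+\cdots+k_s>q$.
\end{thm}

\begin{notation}\label{notation:polynomials}
For integers $0\le a\le k$ with $k\ge 1$, set
$$
U_{k,a}(t):=\sum_{l=0}^{a}\frac{\binom{a}{l}\binom{a+l}{l}}{\binom{k}{l}}(-t)^l
\quad\textup{and}\quad
V_{k,a}(t):=\sum_{l=0}^{k-a}\frac{\binom{k-a}{l}\binom{k+a+1}{l}}{\binom{k}{l}}\,t^l.
$$
The polynomial $V_{k,a}$ has degree $k-a$ and positive coefficients. The polynomial $U_{k,a}$ has degree $a$, and
\begin{equation}\label{eq:linear_term}
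U_{k,a}(t)\equiv 1-\frac{a(a+1)}{k}\,t \pmod{t^2}.
\end{equation}
\end{notation}

These polynomials give the classical Pad\'e approximants of $(1+t)^{k+1}$.

\begin{lemma}\label{lemma:pade}
We have $(1+t)^{k+1}U_{k,a}(t)\equiv V_{k,a}(t)\pmod{t^{k+1}}$.
\end{lemma}

\begin{proof}
Euler's transformation of the hypergeometric series gives
$$(1+t)^{1-c}\,{}_2F_1(-a,a+1;c;-t)={}_2F_1(c+a,c-a-1;c;-t)$$
for general $c$. On each side, the coefficient of $t^l$ is a rational function of $c$ with poles among $0,-1,\ldots,-l+1$. For $l\le k$ we may therefore put $c=-k$. The two series, truncated after $t^k$, then become $U_{k,a}$ and $V_{k,a}$.
\end{proof}

\begin{prop}\label{prop:degrees}
Let $X$ be as in \ref{say:setup}, and let $\sG$ be a regular foliation on $X$ of codimension $q<n$, with normal bundle $\sN$. Then there are real numbers $p_{\ba}\ge0$, indexed by the multi-indices with $0\le a_j\le n_j$ and $|\ba|=q$, such that
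$$\sum_{\ba}p_{\ba}=1\qquad\textup{and}\qquad \deg_j\det\sN=-\sum_{\ba}p_{\ba}\,a_j(a_j+1)\quad\textup{for all } j.$$
\end{prop}

\begin{proof}
Let $t_j$ be the class of $-\omega_j$, and let $R\subset H^{2*}(X,\mathbb{R})$ be the subring generated by the $t_j$. We give $H^{2k}(X,\mathbb{R})$ degree $k$. Since $t_j^{n_j+1}=0$ and $\int_Xt^{\bn}\neq0$, we have
$$R\cong\mathbb{R}[t_1,\ldots,t_m]/(t_1^{n_1+1},\ldots,t_m^{n_m+1}),$$
and the intersection pairing is non-degenerate on $R$. Let $\rho\colon H^{2*}(X,\mathbb{R})\to R$ be the orthogonal projection, so that $\int_X\rho(\alpha)\,g=\int_X\alpha\,g$ for all $g\in R$. The map $\rho$ is $R$-linear and preserves degrees. Set
$$u:=\rho\big(c(\sN)^{-1}\big)\quad\textup{and}\quad v:=\rho\big(c(\sG)\big).$$
From $c(\sG)=c(T_X)\,c(\sN)^{-1}$ and \eqref{eq:chern}, we get $v=u\prod_j(1+t_j)^{n_j+1}$. The element $v$ has degree at most $r=n-q$, the rank of $\sG$. By Theorem \ref{thm:bott}, the element $u$ has degree at most $q$.

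For $0\le a_j\le n_j$, set
$$U_{\ba}:=\prod_jU_{n_j,a_j}(t_j)\quad\textup{and}\quad V_{\ba}:=\prod_jV_{n_j,a_j}(t_j).$$
The homogeneous component of highest degree of $U_{\ba}$ is a non-zero multiple of $t^{\ba}$. That of $V_{\ba}$ is a positive multiple of $t^{\bn-\ba}$. In particular, the $U_{\ba}$ form a basis of $R$. Write $u=\sum_{\ba}p_{\ba}U_{\ba}$. By Lemma \ref{lemma:pade}, we have $v=\sum_{\ba}p_{\ba}V_{\ba}$.

The bound on the degree of $u$ gives $p_{\ba}=0$ for $|\ba|>q$. The bound on the degree of $v$ gives $p_{\ba}=0$ for $|\ba|<q$. For $|\ba|=q$, it follows that $p_{\ba}$ is a positive multiple of the coefficient of $t^{\bn-\ba}$ in $v$. This coefficient is
$$\frac{\int_Xc_r(\sG)\,t^{\ba}}{\int_Xt^{\bn}}=\frac{\int_Xc_r(\sG^*)\,\omega^{\ba}}{\int_X\omega^{\bn}},$$
and it is non-negative by Lemma \ref{lemma:positivity}.

Finally, $c(\sN)^{-1}=1-c_1(\sN)+\cdots$. Comparing terms of degree $0$ and $1$ in $u=\sum_{\ba}p_{\ba}U_{\ba}$ by means of \eqref{eq:linear_term}, we obtain $\sum_{\ba}p_{\ba}=1$ and
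$$\rho\big(c_1(\sN)\big)=-\sum_j\Big(\sum_{\ba}p_{\ba}\,a_j(a_j+1)\Big)\frac{\omega_j}{n_j}.$$
The formula for $\deg_j\det\sN$ now follows from Notation \ref{notation:degree}.
\end{proof}

\section{A lower bound for the degrees}

We now bound the same degrees in terms of the position of $\sN^*$ relative to the factors. The subbundle $\sG$ need not be involutive in this section.

\begin{notation}\label{notation:qj}
Let $X$ be as in \ref{say:setup}, let $\sG\subset T_X$ be a subbundle of corank $q$, and set $\sN:=T_X/\sG$. Define
$$q_j:=\min_{x\in X}\ \dim\big(\sN_x^*\cap T_{j,x}^*\big).$$
The sum of the spaces $\sN_x^*\cap T_{j,x}^*$ is direct, so that $\sum_jq_j\le q$. We say that $\sG$ is \emph{split} if $\sum_jq_j=q$. In that case each $\sN^*\cap T_j^*$ is a subbundle of rank $q_j$, and
$$\sN^*=\bigoplus_j(\sN^*\cap T_j^*),\qquad \sG=\bigoplus_j(\sG\cap T_j).$$
\end{notation}

The integration by parts in the next proof is the one used by Demailly in \cite{demailly}. For $m=1$, the resulting inequality is closely related to the integral formulas of Ranjan \cite{ranjan} and Walczak \cite{walczak}.

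\begin{prop}\label{prop:bound}
In the setting of Notation \ref{notation:qj}, the following holds for every $j$.
\begin{enumerate}
\item[\rm (1)] We have $\deg_j\det\sN\ge-q_j(q_j+1)$.
\item[\rm (2)] Suppose that $\sG$ is split and that equality holds in {\rm (1)}. Then $\nabla_v\xi\in\sN^*$ for every local section $\xi$ of $\sN^*$ and every $v\in T_j$ orthogonal to $\sG\cap T_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $a:=q_j$, $T':=\bigoplus_{k\neq j}T_k$ and $\sW:=\wedge^{q-a}T'^*$. The inclusion $\sN^*\subset\Omega^1_X$ defines a section of $\Omega^q_X\otimes\det\sN$. Let
$$\theta\in H^0\big(X,\wedge^aT_j^*\otimes\sW\otimes\det\sN\big)$$
be its component of degree $a$ in $T_j^*$.

Let $x\in X$, and set $b:=\dim(\sN_x^*\cap T^*_{j,x})\ge a$. Choose a basis $\xi_1,\ldots,\xi_q$ of $\sN^*_x$ whose first $b$ elements lie in $T^*_{j,x}$. The other elements have linearly independent projections to $T'^*_x$. Thus $\theta(x)\neq0$ if and only if $b=a$, and then
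$$\theta(x)=\xi_1\wedge\cdots\wedge\xi_a\otimes w$$
for some $w\in(\sW\otimes\det\sN)_x$. So $X^\circ:=\{\theta\neq0\}$ is a non-empty Zariski open set, and $\mu(X^\circ)=1$. For $x\in X^\circ$, let $D_x\subset T_{j,x}$ be the common kernel of $\xi_1,\ldots,\xi_a$, and let $H_x$ be its orthogonal complement in $T_{j,x}$. Note that $\dim H_x=a$.

Let $h$ be the quotient metric on $\det\sN$, and let $\gamma:=c_1(\det\sN,h)$. Norms and covariant derivatives of $\theta$ are taken with respect to $h$ and the product metric. For $\varepsilon>0$, set
$$h_\varepsilon:=\frac{h}{|\theta|^2+\varepsilon},\qquad s_\varepsilon:=\frac{|\theta|^2}{|\theta|^2+\varepsilon},\qquad
\gamma_\varepsilon:=c_1(\det\sN,h_\varepsilon)=\gamma+\frac{i}{2\pi}\partial\bar\partial\log(|\theta|^2+\varepsilon).$$

\medskip

We first compute $\gamma_\varepsilon$ along $T_j$. Let $v\in T_{j,x}$ with $x\in X^\circ$, and let $v_H$ be its orthogonal projection to $H_x$. The curvature of $\sW$ vanishes on $(v,\bar v)$. Summing \eqref{eq:curvature} over an orthonormal basis of $H_x$ and passing to the dual, we find
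$$\langle\Theta(v,\bar v)\theta,\theta\rangle=\big(a|v|^2+|v_H|^2+\gamma[v]\big)\,|\theta|^2.$$
Since $\theta$ is holomorphic, $\partial\bar\partial|\theta|^2(v,\bar v)=|\nabla_v\theta|^2-\langle\Theta(v,\bar v)\theta,\theta\rangle$. Hence
\begin{equation}\label{eq:pointwise}
\gamma_\varepsilon[v]=(1-s_\varepsilon)\,\gamma[v]-s_\varepsilon\big(a|v|^2+|v_H|^2\big)+Q_\varepsilon(v),
\end{equation}
where
$$Q_\varepsilon(v):=\frac{|\nabla_v\theta|^2}{|\theta|^2+\varepsilon}-\frac{|\langle\nabla_v\theta,\theta\rangle|^2}{(|\theta|^2+\varepsilon)^2}$$
is non-negative by the Cauchy--Schwarz inequality. As $X$ is compact, there is a constant $C\ge 0$, independent of $\varepsilon$, such that on $X^\circ$
\begin{equation}\label{eq:traces}
\tr_D\gamma_\varepsilon\ge-C\quad\textup{and}\quad
\tr_H\gamma_\varepsilon\ge-C(1-s_\varepsilon)-a(a+1)+\tr_HQ_\varepsilon.
\end{equation}

\medskip

We next claim that
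\begin{equation}\label{eq:stokes}
\int_{X^\circ}s_\varepsilon\,\tr_D\gamma_\varepsilon\,d\mu\ge0.
\end{equation}
If $a=n_j$, then $D=0$ and there is nothing to prove. Suppose that $a<n_j$, and consider the closed form
$$\alpha:=\omega_j^{n_j-a-1}\prod_{k\neq j}\omega_k^{n_k}.$$
View $\theta$ as a holomorphic $a$-form with values in $\sW\otimes\det\sN$, where $\det\sN$ now carries the metric $h_\varepsilon$. Let $\{\cdot,\cdot\}$ be the associated sesquilinear pairing on forms, let $\partial_\varepsilon$ be the $(1,0)$-part of the exterior covariant derivative, and let $\Theta_\varepsilon$ be the curvature. Set $\Pi:=i^{a^2}\{\theta,\theta\}$. Because $\bar\partial\theta=0$, we have
$$i\partial\bar\partial\,\Pi=i^{(a+1)^2}\{\partial_\varepsilon\theta,\partial_\varepsilon\theta\}+i^{a^2+1}\{\theta,\Theta_\varepsilon\theta\}.$$
The wedge product with $\alpha$ kills every term containing a differential from a factor other than the $j$-th one. In particular, it kills the curvature of $\sW$. If $\beta$ denotes the component of $\partial_\varepsilon\theta$ in $\wedge^{a+1}T_j^*\otimes\sW\otimes\det\sN$, we get
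$$i\partial\bar\partial\,\Pi\wedge\alpha=i^{(a+1)^2}\{\beta,\beta\}\wedge\alpha-2\pi\,\gamma_\varepsilon\wedge\Pi\wedge\alpha.$$
The first term on the right is a non-negative multiple of $\omega^{\bn}$. Stokes' theorem then yields $\int_X\gamma_\varepsilon\wedge\Pi\wedge\alpha\ge0$. At $x\in X^\circ$, choose a unitary basis $e_1,\ldots,e_{n_j}$ of $T_{j,x}^*$ whose first $a$ elements vanish on $D_x$. Then $\Pi=s_\varepsilon\prod_{l\le a}(i\,e_l\wedge\bar e_l)$, and hence
$$\gamma_\varepsilon\wedge\Pi\wedge\alpha=\kappa\,s_\varepsilon\,(\tr_D\gamma_\varepsilon)\,\omega^{\bn},$$
with $\kappa>0$ depending only on $a$ and $n_j$. This proves \eqref{eq:stokes}.

\medskip

On $X^\circ$ we have
$$\tr_{T_j}\gamma_\varepsilon=s_\varepsilon\tr_D\gamma_\varepsilon+(1-s_\varepsilon)\tr_D\gamma_\varepsilon+\tr_H\gamma_\varepsilon.$$
Integrating, and using \eqref{eq:traces} and \eqref{eq:stokes}, we obtain
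\begin{equation}\label{eq:final}
\deg_j\det\sN\ge-a(a+1)-2C\int_{X^\circ}(1-s_\varepsilon)\,d\mu+\int_{X^\circ}\tr_HQ_\varepsilon\,d\mu.
\end{equation}
The second integral is non-negative. The first tends to $0$ with $\varepsilon$, by dominated convergence. This proves (1).

\medskip

Suppose finally that $\sG$ is split and that $\deg_j\det\sN=-a(a+1)$. Then $\theta$ is the whole section of $\Omega^q_X\otimes\det\sN$ defined by $\sN^*$. It follows that $|\theta|=1$, that $X^\circ=X$, and that $D=\sG\cap T_j$. The computation above is now valid for $\varepsilon=0$, with $s_0=1$. By \eqref{eq:final}, the form $Q_0$ vanishes on $H$. This is the equality case of the Cauchy--Schwarz inequality, so $\nabla_v\theta$ is proportional to $\theta$ for all $v\in H$. If $\xi$ is a local section of $\sN^*$, then $\xi\wedge\theta=0$. Differentiating along $v$ gives $\nabla_v\xi\wedge\theta=0$, that is, $\nabla_v\xi\in\sN^*$. This proves (2).
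\end{proof}

\section{Classification of regular foliations}

We can now combine the results of the last two sections.

\begin{prop}\label{prop:split}
Let $X$ be as in \ref{say:setup}, and let $\sG$ be a regular foliation of positive rank on $X$. Then $\sG$ is split, and $\deg_j\det\sN=-q_j(q_j+1)$ for all $j$.
\end{prop}

\begin{proof}
Let $(p_{\ba})$ be as in Proposition \ref{prop:degrees}, and set $x_j:=\sum_{\ba}p_{\ba}a_j\ge0$. The $p_{\ba}$ are non-negative with sum $1$, and the function $x\mapsto x(x+1)$ is convex. Propositions \ref{prop:degrees} and \ref{prop:bound} therefore give
\begin{equation}\label{eq:convexity}
x_j(x_j+1)\le\sum_{\ba}p_{\ba}\,a_j(a_j+1)=-\deg_j\det\sN\le q_j(q_j+1).
\end{equation}
Hence $x_j\le q_j$. On the other hand, all the multi-indices involved satisfy $|\ba|=q$, and so
$$q=\sum_jx_j\le\sum_jq_j\le q.$$
We conclude that $\sum_jq_j=q$ and that $x_j=q_j$ for all $j$. In particular, both inequalities in \eqref{eq:convexity} are equalities.
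\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:foliations}]
The statement is unchanged if $X$ is replaced by a finite \'etale cover, so we may assume that $X$ is as in \ref{say:setup}. We may also assume that $\sG\neq0$. By Proposition \ref{prop:split}, we have $\sG=\bigoplus_j(\sG\cap T_j)$, where $\sG\cap T_j$ has corank $q_j$ in $T_j$. It remains to show that $q_j\in\{0,n_j\}$ for all $j$. The set $J:=\{j\mid q_j=n_j\}$ will then have the required property.

Suppose that $0<q_j<n_j$ for some $j$. We pull everything back to $\bD$, and fix a slice $S\cong\bB^{n_j}$ on which the other coordinates are constant. The bundle $\sG\cap T_j$ restricts to a regular foliation $\sG_S$ on $S$ of positive rank.

Since $q_j>0$, near a point of $S$ there is a holomorphic function $f$ such that $df$ is a section of $\sN^*$ and $\xi:=d(f_{|S})$ does not vanish. The form $\xi$ is the component of $df$ in $T_j^*$. As $\sG$ is split, it is a section of $\sN^*$ along $S$. Let $v$ be the smooth vector field of type $(1,0)$ on $S$ defined by $\xi=\langle\cdot,v\rangle$. It is orthogonal to $\sG_S$. By Propositions \ref{prop:split} and \ref{prop:bound}(2), we have $\nabla_v\xi\in\sN^*$.

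The form $\xi$ is closed and the connection is torsion-free, so $\nabla\xi$ is symmetric. For any $w\in\sG_S$, we obtain
$$w\big(|\xi|^2\big)=\langle\nabla_w\xi,\xi\rangle=(\nabla_w\xi)(v)=(\nabla_v\xi)(w)=0.$$
The function $|\xi|^2$ is real, and hence it is locally constant on the leaves of $\sG_S$. Restricting $\xi$ to a small disc embedded in a leaf contradicts Lemma \ref{lemma:constant_norm}. The theorem follows.
\end{proof}

\begin{rem}
Regularity is essential, even against isolated singularities: if $\dim X\ge2$ and $\sL$ is sufficiently ample, a general section of $T_X\otimes\sL$ defines a foliation by curves with a finite non-empty singular set. The theorem also fails if a flat factor is allowed. Let $C$ be a curve of genus at least $2$ with a non-zero holomorphic $1$-form $\eta$, and let $E$ be an elliptic curve with coordinate $z$. Then $dz-\eta$ defines a regular foliation on $C\times E$ which is induced by neither projection.
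\end{rem}

\begin{rem}
We make no claim about domains with an irreducible factor of rank at least $2$. Both Lemma \ref{lemma:pade} and the constant in Proposition \ref{prop:bound} are specific to balls.
\end{rem}

\section{Equivariant maps and submersions}

We end with the application to holomorphic maps.

\begin{proof}[Proof of Theorem \ref{thmintro:submersions}]
Let $\varphi$ be as in (1). The kernel of $d\varphi$ is a $\Gamma$-invariant regular foliation on $\bD$, and so it descends to $X$. By Theorem \ref{thmintro:foliations}, it is the kernel of $d\pi_J$ for some $J$. The fibers of $\pi_J$ are connected, and hence $\varphi=\psi\circ\pi_J$ with $d\psi$ injective. This proves (1).

To prove (2), we may assume that $\Gamma\subset G$. Apply (1) to the composition $\bD\to X\to Y$, with the trivial action on $Y$. The resulting map $\psi\colon\bD_J\to Y$ is both an immersion and a submersion. Let $I$ be the complement of $J$, and write $G=G_I\times G_J$ accordingly. Let $\Lambda_I$ and $\Lambda_J$ be the projections of $\Gamma$ to the two factors, and set $\Gamma_I:=\Gamma\cap G_I$ and $\Gamma_J:=\Gamma\cap G_J$.

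We have $\psi\circ\lambda=\psi$ for all $\lambda\in\Lambda_J$. Since $\psi$ is locally injective, an element of $\Lambda_J$ close to the identity fixes an open set pointwise, and so is trivial. Thus $\Lambda_J$ is discrete. It follows that $\Gamma G_I$ is closed in $G$, and therefore that $\Gamma_I$ is a cocompact lattice in $G_I$. The group $G_I$ is semisimple, with trivial center and no compact factor. By Borel's density theorem, the normalizer of $\Gamma_I$ in $G_I$ is discrete (see \cite[Chapter V]{raghunathan}). This normalizer contains $\Lambda_I$. So $\Lambda_I$ is discrete, and $\Gamma_J$ is a cocompact lattice in $G_J$ by the same argument.

Set $X_1:=\Gamma_I\backslash\bD_I$ and $X_2:=\Gamma_J\backslash\bD_J$. These are compact manifolds, and $X_1\times X_2\to X$ is a finite \'etale cover. The map $\psi$ descends to a surjective local biholomorphism $X_2\to Y$, which is a finite \'etale cover because $X_2$ is compact.
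\end{proof}

\end{document}
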